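\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\newtheorem{remark}[para]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem*{introA}{Theorem \ref{cusped}}
\newtheorem*{introB}{Theorem \ref{closed}}
\newtheorem*{introC}{Theorem \ref{finite}}
\newtheorem*{introD}{Theorem \ref{restricted}}
\numberwithin{equation}{para}

\newcommand\HH{\mathbf H}
\newcommand\FF{\mathbf F}
\newcommand\CC{\mathbf C}
\newcommand\ZZ{\mathbf Z}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\sys{sys}
\DeclareMathOperator\arcsinh{arcsinh}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\begin{document}

\title{Homology rank, hyperbolic volume and the Weeks manifold}
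\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a finite-volume orientable hyperbolic $3$-manifold and let $p$ be
a prime. We show that $\dim H_1(M;\FF_p)<2.1\cdot\vol M$ unless $M$ belongs
to a finite set of closed manifolds which does not depend on $p$. This set is
not empty: for the Weeks manifold and $p=5$, the ratio of homology rank to
volume is $2.1215\ldots$. For every $M$ we show that
$\dim H_1(M;\FF_p)<6.17\cdot\vol M$. The best coefficients known before, due
to Guzman and Shalen, were $168.602$ in general and about $158$ under
restrictions on surfaces of low genus.
\end{abstract}

\maketitle

\section{Introduction}

The volume of a hyperbolic $3$-manifold bounds its homology linearly. That
is, for a suitable constant $\lambda$, every finite-volume orientable
hyperbolic $3$-manifold $M$ and every prime $p$ satisfy
\begin{equation}\label{basic}
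\dim H_1(M;\FF_p)\le\lambda\cdot\vol M.
\end{equation}
Agol, Leininger and Margalit \cite[Proposition 2.2]{alm} proved this with
$\lambda=334.08$, and Guzman and Shalen \cite{ratioI} lowered the constant to
$168.602$. In \cite[Theorems 7.8 and 7.9]{ratioII} they obtained $157.763$
for closed manifolds and $158.12$ for manifolds with cusps, assuming that
certain surface subgroups or incompressible surfaces of low genus are absent.

In the other direction, the Weeks manifold $W$ has volume $0.9427\ldots$ and
first homology $\ZZ/5\oplus\ZZ/5$. So (\ref{basic}) forces
\[
\lambda\ge\lambda_W:=2/\vol W=2.1215\ldots,
\]
and it is natural to conjecture that $\lambda_W$ is the best constant. We
prove this conjecture for all non-compact manifolds, and for all but finitely
many closed ones. We write $\sys M$ for the length of a shortest closed
geodesic in $M$.

\begin{introA}
Let $M$ be a non-compact, finite-volume, orientable hyperbolic $3$-manifold,
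and let $p$ be a prime. Then $\dim H_1(M;\FF_p)<2.0993\cdot\vol M$.
\end{introA}

\begin{introB}
Let $M$ be a closed, orientable hyperbolic $3$-manifold, and let $p$ be a
prime. Then
\[
\dim H_1(M;\FF_p)<2.0993\cdot\vol M+4.8\cdot\sys M
\quad\text{and}\quad
\dim H_1(M;\FF_p)<6.17\cdot\vol M.
\]
\end{introB}

\begin{introC}
With finitely many exceptions up to isometry, a finite-volume orientable
hyperbolic $3$-manifold $M$ satisfies $\dim H_1(M;\FF_p)<2.1\cdot\vol M$ for
every prime $p$. If $\dim H_1(M;\FF_p)\ge\lambda_W\cdot\vol M$ for some $p$,
then $M$ is closed and $\vol M<1600$.
\end{introC}

Thus the best constant in (\ref{basic}) lies between $2.12$ and $6.17$, and
it is attained by a closed manifold of volume less than $1600$. We have not
determined the finite set of exceptions, so we do not prove that the best
constant is $\lambda_W$. Also, unlike those of \cite{ratioI,ratioII}, our
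results concern homology only, and not the rank of $\pi_1(M)$.

In the setting of \cite[Theorem 7.8]{ratioII} the uniform constant can be
lowered further, and for $p=2$ no topological hypothesis is needed.

\begin{introD}
Let $M$ be a closed, orientable hyperbolic $3$-manifold, and let $p$ be a
prime. If $p=2$, or if $\pi_1(M)$ contains no closed orientable surface group
of genus $2$, $3$ or $4$, then $\dim H_1(M;\FF_p)<4.5\cdot\vol M$.
\end{introD}

The papers \cite{alm,ratioI,ratioII} count the edges of a graph dual to a
Voronoi decomposition. We instead attach a definite amount of volume to each
member of a homology basis. Suppose that $M$ has cusps and that
$r=\dim H_1(M;\FF_p)$. The homology of $M$ relative to its cusps has
dimension $r-1$. We choose a basis for it consisting of geodesic arcs, each
as short as possible given its predecessors, in the manner of Gromov's short
bases \cite{gromov}. Around a lift of each arc we place a double cone of
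volume $\pi\log(4/3)=0.9037\ldots$, which we call a \emph{spindle}. The
classical reduction inequality for binary Hermitian forms shows that
different spindles have disjoint images in $M$.

The difficulty is that a spindle need not embed in $M$. We show that its
image has volume at least $0.6837$ unless it passes near a short closed
geodesic. We then show that the total shortfall caused by one such geodesic
is at most a fixed fraction of the volume of a region surrounding it, and
that these regions are disjoint. This gives Theorem \ref{cusped}. The closed
case is reduced to it by drilling a geodesic, as in \cite{acs}. For this we
prove an explicit form of a recent theorem of Viaggi \cite{viaggi}, by his
method.

The regions around short geodesics are constructed in Section
\ref{regions}. Spindles are introduced in Section \ref{spindles}, and their
images are estimated in Sections \ref{images} and \ref{crowded}. Section
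\ref{drilling} treats drilling, and the theorems are proved in Section
\ref{main}.

We use the following conventions. Hyperbolic manifolds are complete and
orientable. Visual measure has total mass $1$. The numerical estimates in the
proofs are values of elementary functions that are written out in the text.

\section{Regions around cusps and short geodesics}\label{regions}

\begin{para}\label{standing}
We use two known facts about a finite-volume hyperbolic $3$-manifold whose
first homology mod $p$ has dimension at least $4$. First, any two
non-commuting elements of its fundamental group freely generate a free group
(the case $k=2$ of \cite[Corollary 7.4]{accs}). Second, two elements that
move some point of $\HH^3$ less than $\log3$ must commute
\cite[Corollary 4.2]{acs}.

\emph{Throughout Sections \ref{regions}--\ref{crowded}, $N=\HH^3/\Gamma$ is
non-compact and of finite volume, and $r=\dim H_1(N;\FF_p)\ge5$.}

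A maximal abelian subgroup of $\Gamma$ is either a cusp group or a cyclic
loxodromic group. It is its own normalizer, and it is the centralizer of each
of its non-trivial elements.
\end{para}

The use of Dehn filling in the next proof follows \cite[Section 4]{acs}.

\begin{lemma}\label{free product}
If $Z$ is a maximal abelian subgroup of $\Gamma$ and $g\in\Gamma-Z$, then
$\langle Z,g\rangle$ is the free product $Z*\langle g\rangle$.
\end{lemma}

\begin{proof}
For cyclic $Z$ this is contained in \ref{standing}. Let $Z$ be a cusp group.
Fix a non-trivial $h\in Z$ and a non-empty reduced word in
$Z*\langle g\rangle$. By Thurston's Dehn filling theorem \cite{thurston},
long fillings of this cusp are hyperbolic, and their holonomy representations
converge to that of $N$. So there is a hyperbolic filling $N'$ in whose
fundamental group the commutator $[h,g]$ and all letters of the word are
non-trivial. The image of $Z$ is cyclic, and its generator does not commute
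with the image of $g$. Since $\dim H_1(N';\FF_p)\ge r-1\ge4$, these two
elements freely generate a free group. Hence the word is non-trivial in
$\pi_1(N')$, and therefore in $\Gamma$.
\end{proof}

\begin{definition}
Let $Z$ be a maximal abelian subgroup of $\Gamma$ and let $y\in\HH^3$. Let
$\Omega_Z(y)$ be the set of endpoints of the rays from $y$ that stay in the
closed Dirichlet domain of $Z$ centered at $y$. Let $\theta_Z(y)$ be its
visual measure from $y$. We define the $Z$-invariant set
\[
U_Z=\{y\in\HH^3:\theta_Z(y)<1/2\}.
\]
Write $B_T$ for the ball of radius $T$ about $y$, and $B_T/Z$ for its image
in $\HH^3/Z$. The volume of this image is that of the part of $B_T$ in the
Dirichlet domain. As that domain is convex,
\begin{equation}\label{theta}
\theta_Z(y)=\lim_{T\to\infty}\vol(B_T/Z)/\vol B_T.
\end{equation}
\end{definition}

\begin{proposition}\label{U}
Let $Z$ be a maximal abelian subgroup of $\Gamma$.
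\begin{enumerate}
\item If a non-trivial element of $Z$ moves $y$ less than $\log3$, then
$y\in U_Z$.
\item If $Z$ is a cusp group, then $\vol(U_Z/Z)\ge\pi/2$.
\item If $Z$ is cyclic and its generator has translation length $\ell<1$,
then $\vol(U_Z/Z)\ge\frac\pi2(1-\frac32\ell)$.
\item If $Z_1,\dots,Z_m$ are pairwise non-conjugate cyclic maximal abelian
subgroups, then $\sum_j\vol(U_{Z_j}/Z_j)\le\vol N-\pi/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $g\in Z$ move $y$ a distance $d>0$. Every $\langle g\rangle$-orbit
that meets $B_T$ meets $B_T-gB_T$. The volume of $B_T\cap gB_T$ is twice that
of the part of $B_T$ in a half-space at distance $d/2$ from $y$, and such a
half-space has visual measure $1/(1+e^d)$. By (\ref{theta}),
$\theta_Z(y)\le1-2/(1+e^d)$. This is less than $1/2$ if $d<\log3$.

For (2) and (3), note that two distinct $Z$-translates of
$\Omega=\Omega_Z(y)$ meet in a subset of a circle.

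(2) Let $Z$ act on the upper half-space by translations, with coarea $A$, and
let $y$ have height $t$. Then $\Omega$ has Euclidean area at most $A$. Among
sets of visual measure at least $1/2$, the disk of radius $t$ below $y$ has
least area. So $y\in U_Z$ if $\pi t^2>A$. This horoball has volume $\pi/2$
modulo $Z$.

(3) If the axis joins $0$ to $\infty$, the measure $\mu=d^2z/|z|^2$ is
$Z$-invariant, and $\mu(\Omega)\le2\pi\ell$. Now use the ball model with $y$
at the origin. Put $\tau=\tanh\rho$, where $\rho$ is the distance from $y$ to
the axis. We may take the ends of the axis to be
$P_\pm=(\tau,0,\pm\sqrt{1-\tau^2})$. The density of $\mu$ with respect to
area on the unit sphere is
\[
\frac{|P_+-P_-|^2}{|\xi-P_+|^2|\xi-P_-|^2}
=\frac{1-\tau^2}{(1-\tau\xi_1)^2-(1-\tau^2)\xi_3^2}
\ge\frac{1-\tau^2}{(1-\tau\xi_1)^2}.
\]
The last function is non-decreasing in $\xi_1$, and its integral over the
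hemisphere $\xi_1\le0$ is $2\pi(1-\tau)$. So $\theta_Z(y)\ge1/2$ implies
$\ell\ge1-\tau$. Thus $U_Z$ contains the tube $\tanh\rho<1-\ell$. Modulo $Z$
this tube has volume $\pi(1-\ell)^2/(2-\ell)\ge\frac\pi2(1-\frac32\ell)$.

(4) Fix a cusp group $Z_0$, and let $Z\ne Z'$ be conjugates of members of
$\{Z_0,\dots,Z_m\}$. Either one of them is cyclic or they are conjugate to
each other. In both cases Lemma \ref{free product} shows that
$G=\langle Z,Z'\rangle$ is the free product $Z*Z'$. So the graph with
vertices the cosets $Zg$ and $Z'g$, and one edge from $Zg$ to $Z'g$ for each
$g\in G$, is a tree. For $z\in\HH^3$, the edges $g$ with $gz\in B_T$ form a
finite forest, which has at least as many vertices as edges. Integrating over
$z$ in a fundamental domain of $G$ gives
\[
\vol B_T\le\vol(B_T/Z)+\vol(B_T/Z').
\]
Hence $\theta_Z+\theta_{Z'}\ge1$, so that $U_Z\cap U_{Z'}=\emptyset$. It
follows that the sets $U_{Z_j}/Z_j$, $0\le j\le m$, embed disjointly in $N$.
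Now apply (2) to $Z_0$.
\end{proof}

\begin{remark}
If $g_1,\dots,g_k$ freely generate a discrete group, the same count in the
Cayley tree gives $\sum_i\vol(B_T\cap g_iB_T)\le\vol B_T$. In the limit this
is the $\log(2k-1)$ Theorem \cite[Theorem 4.1]{acs}. Lower bounds for tube
volumes were first derived from that theorem in \cite[Section 10]{accs}.
\end{remark}

\section{Short bases and spindles}\label{spindles}

\begin{para}\label{model}
We regard a point $y\in\HH^3$ as a positive definite Hermitian form
$\langle\cdot,\cdot\rangle_y$ of determinant $1$ on $\CC^2$, with norm
$|\cdot|_y$. The group $\mathrm{SL}_2(\CC)$ acts so that $|ga|_{gy}=|a|_y$.
Elements of $\Gamma$ are represented by matrices, whose signs will not
matter. Write $a\wedge b=\det(a,b)$. The following facts are standard.
\begin{itemize}
\item $|a|_y^2|b|_y^2-|\langle a,b\rangle_y|^2=|a\wedge b|^2$.
\item If $e,e'$ is an orthonormal basis for the form $m$, then
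$2\cosh\dist(y,m)=|e|_y^2+|e'|_y^2$.
\item A vector $a\ne0$ defines the horoball $\{y:|a|_y<1\}$, which determines
$a$ up to a scalar of modulus $1$. The horoballs of $a$ and $b$ are disjoint
if and only if $|a\wedge b|\ge1$.
\end{itemize}
The number $|a\wedge b|$ is the three-dimensional version of Penner's lambda
length \cite{penner}.
\end{para}

\begin{para}\label{basis}
For each cusp group, the points moved less than $\log3$ by one of its
non-trivial elements form a horoball. By \ref{standing} these horoballs are
disjoint. Let $\mathcal H$ be the set of them; we represent each by a vector.
Let $C\subset N$ be the union of their images, and set $V=H_1(N,C;\FF_p)$.
By duality $V\cong H^2(N;\FF_p)$, and since $\chi(N)=0$ we have
$\dim V=r-1$.

For $a,b\in\mathcal H$, a path from $a$ to $b$ defines a class $[a,b]\in V$.
These classes span $V$, and
\[
[a,b]+[b,b']=[a,b'],\qquad[ga,gb]=[a,b]\quad(g\in\Gamma).
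\]
Consequently $\phi(g)=[a,ga]$ is independent of $a$, and $\phi:\Gamma\to V$
is a homomorphism.

Put $V_0=0$. For $i=1,\dots,r-1$, choose $a_i,a_i'\in\mathcal H$ with
$[a_i,a_i']\notin V_{i-1}$ and with $w_i=|a_i\wedge a_i'|$ as small as
possible, and put $V_i=V_{i-1}+\FF_p[a_i,a_i']$. The minimum exists because
only finitely many $\Gamma$-orbits of pairs of horoballs lie within a given
distance. We have $1\le w_1\le\dots\le w_{r-1}$, and
\begin{equation}\label{short}
[a,b]\notin V_{i-1}\quad\Longrightarrow\quad|a\wedge b|\ge w_i.
\end{equation}
We say that $a$ and $b$ lie in the same \emph{$i$-class} if
$[a,b]\in V_{i-1}$. The group $\Gamma$ permutes the $i$-classes. Let $G_i$ be
the stabilizer of the unordered pair formed by the $i$-classes of $a_i$ and
$a_i'$.
\end{para}

\begin{definition}
The \emph{spindle} of a basis $a,a'$ of $\CC^2$ is
\[
S(a,a')=\{y\in\HH^3:\ 2|\langle a,a'\rangle_y|<\min(|a|_y^2,|a'|_y^2)\}.
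\]
We set $S_i=S(a_i,a_i')$, and we denote its image in $N$ by $\bar S_i$.
\end{definition}

\begin{lemma}\label{reduction}
If $y\in S(a,a')$ and $x,x'$ are non-zero complex numbers, then
\[
|xa+x'a'|_y>\min(|x|,|x'|)\cdot\max(|a|_y,|a'|_y).
\]
\end{lemma}

\begin{proof}
Put $\alpha=|a|_y^2$ and $\alpha'=|a'|_y^2$, and assume $\alpha\le\alpha'$.
Put $X=|x|$, $X'=|x'|$ and $\mu=\min(X,X')$. Then
\[
|xa+x'a'|_y^2>X^2\alpha+X'^2\alpha'-XX'\alpha
\ge\mu^2\alpha'+(X^2+X'^2-\mu^2-XX')\alpha\ge\mu^2\alpha'.\qedhere
\]
\end{proof}

\begin{proposition}\label{disjoint}
If $g\in\Gamma$ and $S_i\cap gS_j\ne\emptyset$, then $i=j$ and $g\in G_i$. In
particular $\bar S_1,\dots,\bar S_{r-1}$ are pairwise disjoint.
\end{proposition}

\begin{proof}
We may assume $i\le j$. Suppose that $i<j$, or that $i=j$ and $g\notin G_i$.
We claim that the two pairs can be labeled $\{a,a'\}=\{a_i,a_i'\}$ and
$\{b,b'\}=\{ga_j,ga_j'\}$ so that
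\[
|b'\wedge a|\ge w_j,\qquad|b'\wedge a'|\ge w_j,\qquad|a'\wedge b|\ge w_i.
\]
Indeed, $ga_j$ and $ga_j'$ lie in different $j$-classes, and in either case
one of these classes contains neither $a_i$ nor $a_i'$. Call the
corresponding horoball $b'$. One of $a_i,a_i'$ lies outside the $i$-class of
$b$; call it $a'$. The claim now follows from (\ref{short}).

By Cramer's rule, both coordinates of $b'$ in the basis $a,a'$ have modulus
at least $w_j/w_i$. Both coordinates of $a'$ in the basis $b,b'$ have modulus
at least $w_i/w_j$. At a point $y\in S_i\cap gS_j$, Lemma \ref{reduction}
would give $|b'|_y>(w_j/w_i)|a'|_y>|b'|_y$, which is absurd.
\end{proof}

\section{The image of a spindle}\label{images}

\begin{para}\label{coordinates}
Fix $i$, and put $e=a_i/\sqrt{w_i}$ and $e'=a_i'/\sqrt{w_i}$. Let $m_i$ be
the point for which $e,e'$ is orthonormal. For $y\in\HH^3$ write
\[
\alpha=|e|_y^2,\qquad\alpha'=|e'|_y^2,\qquad\beta=\langle e,e'\rangle_y,
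\]
so that $\alpha\alpha'-|\beta|^2=1$. The map $y\mapsto(\beta/\alpha,1/\alpha)$
is an isometry onto the upper half-space. On the half $\alpha\le\alpha'$ of
$\HH^3$ we use the coordinates $\zeta=\beta/\alpha$ and
$u=\alpha/\alpha'\in(0,1]$. Since $\alpha^2=u/(1-u|\zeta|^2)$, the volume
element is
\[
\alpha\,d\alpha\,d^2\zeta=\frac{du\,d^2\zeta}{2(1-u|\zeta|^2)^2}.
\]
On the other half we use $\zeta=\beta/\alpha'$ and $u=\alpha'/\alpha$, with
the same volume element. In each half, $S_i$ is given by $|\zeta|<1/2$.
Integration gives, for $0<q\le1$,
\begin{equation}\label{spindle volume}
\vol\{2|\beta|<\sqrt q\,\min(\alpha,\alpha')\}=-\pi\log(1-q/4)\ge\pi q/4.
\end{equation}
In particular $S_i$ has volume $\sigma:=\pi\log(4/3)=0.90377\ldots$.

For $g\in\Gamma$ we write $ge=Ae+Ce'$ and $ge'=Be+De'$. Then
\begin{equation}\label{entries}
|A|=\frac{|ga_i\wedge a_i'|}{w_i},\quad
|B|=\frac{|ga_i'\wedge a_i'|}{w_i},\quad
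|C|=\frac{|ga_i\wedge a_i|}{w_i},\quad
|D|=\frac{|ga_i'\wedge a_i|}{w_i},
\end{equation}
and
\begin{equation}\label{displacement}
2\cosh\dist(m_i,gm_i)=|A|^2+|B|^2+|C|^2+|D|^2.
\end{equation}
\end{para}

\begin{definition}
For $t\ge0$, $0<u\le1$ and $d>0$, set $x=\tanh(d/2)$ and
\[
F_u(t)=\int_{|\zeta|<1/2,\ \re\zeta\ge t}\frac{d^2\zeta}{2(1-u|\zeta|^2)^2},
\qquad
K(d)=\int_0^1\bigl(F_u(x)+F_u(x/u)\bigr)\,du.
\]
\end{definition}

\begin{lemma}\label{K}
The functions $F_u$ and $K$ are convex and non-increasing. We have $K(d)=0$
for $d\ge\log3$, and
\[
K(\tfrac12\log3)<0.11,\qquad K(\tfrac13\log3)<0.186.
\]
\end{lemma}

\begin{proof}
For $t<1/2$ put $h=\sqrt{1/4-t^2}$. Then
\[
-F_u'(t)=\int_0^1\frac{h\,dv}{(1-u/4+uh^2(1-v^2))^2}.
\]
The integrand is non-decreasing in $h$, because $3uh^2\le1-u/4$. So $F_u$ is
convex and non-increasing. Since $\tanh(d/2)$ is concave and increasing, the
same holds for $K$. If $d\ge\log3$ then $x\ge1/2$ and $K(d)=0$.

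Let $x<1/2$. Write $\xi=\re\zeta$, and let $\Sigma$ be the segment
$|\zeta|<1/2$, $\xi\ge x$. Integrating in $u$ gives
\[
K(d)=\int_\Sigma\Bigl(\frac1{1-|\zeta|^2}
-\frac{x}{2(\xi-x|\zeta|^2)}\Bigr)d^2\zeta .
\]
We bound the first term by its linear interpolant in
$|\zeta|^2\in[x^2,1/4]$. For the second we use
$x/(\xi-x|\zeta|^2)\ge x/\xi+x^2|\zeta|^2/\xi^2$. This yields
\begin{equation}\label{K bound}
K(d)\le\frac{4\bigl((\frac34-x^2)I_0+I_1\bigr)}{3(1-x^2)}
-\frac x2I_2-\frac{x^2}2I_3,
\end{equation}
where $I_0,\dots,I_3$ are the integrals over $\Sigma$ of $1$, $|\zeta|^2$,
$1/\xi$ and $|\zeta|^2/\xi^2$. With $\cos\psi=2x$, these are
\begin{gather*}
I_0=\frac{\psi-\sin\psi\cos\psi}4,\qquad
I_1=\frac{3\psi-\sin\psi\cos\psi\,(1+2\cos^2\psi)}{96},\\
I_2=\log\frac{1+\sin\psi}{\cos\psi}-\sin\psi,\qquad
I_3=\frac{\sin^3\psi}{6\cos\psi}.
\end{gather*}
The rounded values are as follows.
\[
\begin{array}{c|cccccc}
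d&x&I_0&I_1&I_2&I_3&\text{bound (\ref{K bound})}\\ \hline
\frac12\log3&0.267949&0.138194&0.023993&0.391619&0.187167&0.10991\\
\frac13\log3&0.181083&0.215657&0.033068&0.742154&0.372690&0.18550
\end{array}
\]
This proves the two inequalities.
\end{proof}

\begin{lemma}\label{caps}
Let $g\in\Gamma$ be non-trivial, and let $d=\dist(m_i,gm_i)$. Then the
\emph{cap}
\[
\{y\in S_i:\dist(y,gm_i)\le\dist(y,m_i)\}
\]
has volume at most $K(d)$, and it is empty if $d\ge\log3$.
\end{lemma}

\begin{proof}
The horoballs $ga_i$ and $ga_i'$ lie in different $i$-classes. So
(\ref{short}) and (\ref{entries}) show that $E=|A|^2+|B|^2-1$ and
$E'=|C|^2+|D|^2-1$ are non-negative. By (\ref{displacement}),
$E+E'=2\cosh d-2$. The number $X=A\bar C+B\bar D$ satisfies
\[
|X|^2=(1+E)(1+E')-1\le\sinh^2d.
\]
The cap is defined by $|ge|_y^2+|ge'|_y^2\le\alpha+\alpha'$, that is, by
$-2\re(X\beta)\ge E\alpha+E'\alpha'$. After a rotation of the $\beta$-plane
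it is therefore contained in the set
\[
\re\beta\ge x\bigl(\theta\alpha+(1-\theta)\alpha'\bigr),\qquad
x=\tanh(d/2),\quad\theta=E/(E+E').
\]
This set misses $S_i$ if $x\ge1/2$. In general it meets $S_i$ in volume
\[
\int_0^1\Bigl(F_u\bigl(x(\theta+\tfrac{1-\theta}u)\bigr)
+F_u\bigl(x(1-\theta+\tfrac\theta u)\bigr)\Bigr)du .
\]
This is a convex function of $\theta\in[0,1]$ which equals $K(d)$ at both
endpoints.
\end{proof}

\begin{definition}\label{Q}
Let $Q_i$ be the set of non-trivial $g\in G_i$ with $\dist(m_i,gm_i)<\log3$.
It is closed under inversion. If $\dist(m_i,gm_i)\ge\log3$, then Lemma
\ref{caps}, applied to $g$ and $g^{-1}$, shows that the bisector of $m_i$ and
$gm_i$ separates $S_i$ from $gS_i$. With Proposition \ref{disjoint} this
gives
\begin{equation}\label{overlap}
g\ne1,\quad S_i\cap gS_i\ne\emptyset\quad\Longrightarrow\quad g\in Q_i.
\end{equation}
We call the index $i$ \emph{crowded} if $Q_i$ has more than two elements. We
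set
\[
c=0.6837,\qquad\delta_i=1-\vol(\bar S_i)/c.
\]
\end{definition}

\begin{proposition}\label{deficiency}
If $i$ is not crowded, then $\delta_i\le0$. If $i$ is crowded, then $Q_i$
lies in a unique maximal abelian subgroup. This subgroup is cyclic, its
generator has translation length $\ell<\frac12\log3$, and
$\delta_i\le1-\frac32\ell$.
\end{proposition}

\begin{proof}
If the caps of $g$ and $g^{-1}$ are removed from $S_i$, what remains is
disjoint from its translate by $g$.

Suppose that $i$ is not crowded. If $Q_i=\emptyset$ then
$\vol\bar S_i=\sigma$. Otherwise $Q_i=\{g,g^{-1}\}$. Then $g^2\in G_i-Q_i$,
so $g^2$ moves $m_i$ at least $\log3$, and $g$ moves it at least
$\frac12\log3$. By (\ref{overlap}) and Lemmas \ref{K} and \ref{caps},
$\vol\bar S_i\ge\sigma-0.22>c$.

Suppose that $i$ is crowded. The elements of $Q_i$ commute, by
\ref{standing}. For any $b\in\mathcal H$, one of $|b\wedge a_i|$ and
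$|b\wedge a_i'|$ is at least $w_i$. As $a_i$ and $a_i'$ have norm
$\sqrt{w_i}$ at $m_i$, it follows that $|b|_{m_i}\ge\sqrt{w_i}\ge1$. So $m_i$
lies in no horoball of $\mathcal H$, and $Q_i$ contains no parabolic element.
Hence $Q_i$ lies in a cyclic maximal abelian subgroup $\langle g_0\rangle$.
It contains some $g_0^k$ with $k\ge2$, so $\ell<\frac12\log3$.

Choose an integer $j$ with $j\ell\in J=[\frac13\log3,\frac23\log3]$. Remove
from $S_i$ the caps of $g_0^{\pm j}$ and $g_0^{\pm2j}$. The caps of the other
non-trivial powers of $g_0^j$ are empty, so the remainder injects into
$\HH^3/\langle g_0^j\rangle$. By (\ref{overlap}) it maps at most $j$-to-one
to $N$. Thus
\[
\vol\bar S_i\ge f(j\ell)/j,\qquad\text{where }f(t)=\sigma-2K(t)-2K(2t).
\]
By convexity $K(\frac23\log3)\le\frac23K(\frac12\log3)$. So Lemma \ref{K}
gives $f(\frac13\log3)>0.385$ and $f(\frac23\log3)>0.757$. At these two
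points $\frac32ct$ is less than $0.376$ and $0.752$ respectively. Since $f$
is concave, $f(t)\ge\frac32ct$ on $J$. Hence $\vol\bar S_i\ge\frac32c\ell$.
\end{proof}

\section{Crowded indices}\label{crowded}

Fix a cyclic maximal abelian subgroup $Z=\langle g_0\rangle$. We say that a
crowded index $i$ \emph{belongs} to $Z$ if $Q_i$ lies in a conjugate of $Z$.
The goal of this section is the following estimate.

\begin{proposition}\label{total}
The sum of the $\delta_i$ over the indices belonging to $Z$ is at most
$\frac2\pi\vol(U_Z/Z)$.
\end{proposition}

\begin{para}\label{torus}
We may assume that some index belongs to $Z$, so that $g_0$ has translation
length $\ell<\frac12\log3$. After replacing pairs $(a_i,a_i')$ by
$\Gamma$-translates, we may assume $Q_i\subset Z$ for each such index. We
call such an index \emph{ordinary} if
\[
[a_i,a_i']\notin V_{i-1}+\FF_p\,\phi(g_0).
\]
If $i$ is not ordinary then $\phi(g_0)\in V_i-V_{i-1}$. So at most one index
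belonging to $Z$ fails to be ordinary.

Conjugate so that the elements of $Z$ are the matrices
$\pm\mathrm{diag}(e^{\omega/2},e^{-\omega/2})$ with $\omega\in\Lambda$. Here
$\Lambda\subset\CC$ is a lattice of coarea $2\pi\ell$ containing
$2\pi\sqrt{-1}$. Put $\kappa(\omega)=|\sinh(\omega/2)|$, so that
\[
\kappa(\omega)^2=\sinh^2(\tfrac12\re\omega)+\sin^2(\tfrac12\im\omega).
\]
We have
\begin{equation}\label{compare}
|\omega|\ge2\arcsinh\kappa(\omega);\qquad
|\omega|\le2\arcsin\kappa(\omega)
\ \text{ if }|\im\omega|\le\pi\text{ and }\kappa(\omega)\le1.
\end{equation}
The second inequality holds because $\arcsin^2\sqrt t$ is convex and vanishes
at $0$, and is therefore superadditive.

No horoball of $\mathcal H$ is centered at an end of the axis of $Z$. So, up
to a scalar of modulus $1$, each $a\in\mathcal H$ has the form
$2^{-1/2}e^{\tau(a)/2}(e^{z(a)/2},e^{-z(a)/2})$ with $\tau(a)$ real. If
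$g\in Z$ corresponds to $\omega\in\Lambda$, then
\begin{equation}\label{wedge}
|ga\wedge b|=e^{(\tau(a)+\tau(b))/2}\,\kappa\bigl(z(a)-z(b)+\omega\bigr).
\end{equation}
For each ordinary $i$ we label the pair so that $\tau(a_i)\ge\tau(a_i')$, and
we put $\eta_i=w_ie^{-\tau(a_i)}$. Finally, let $\nu$ be a shortest non-zero
vector of $\Lambda$, and put
\[
h=|\nu|/2,\qquad\kappa=\kappa(\nu),\qquad L=\pi\ell/h.
\]
The flat torus $\CC/\Lambda$ projects orthogonally onto a circle of length
$L$, with fibers of length $2h$ parallel to $\nu$.
\end{para}

\begin{lemma}\label{one index}
If $i$ is an ordinary index, then:
\begin{enumerate}
\item $\kappa^2<0.22$, $\ \arcsinh\kappa\le h\le\arcsin\kappa$, and
$\sinh^2(\frac12\re\nu)\le\min(\kappa^2,0.0774)$;
\item $\sqrt{3\kappa^2(1-\kappa^2)}<\eta_i<1.01$, and hence
$\kappa/\eta_i<0.66$;
\item $L^2/4+h^2\ge4\arcsinh^2\sqrt{6\kappa^2(1-\kappa^2)}$;
\item $\delta_i\le1-1.148\,\kappa/\eta_i$.
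\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mu=z(a_i)-z(a_i')$ and
$s=\kappa(\mu)=w_ie^{-(\tau(a_i)+\tau(a_i'))/2}\ge\eta_i$. Let $g\in Z$
correspond to $\omega$. Since $i$ is ordinary, neither $[ga_i,a_i']$ nor
$[ga_i',a_i]$ lies in $V_{i-1}$. By (\ref{short}), (\ref{entries}) and
(\ref{wedge}),
\begin{equation}\label{ordinary entries}
|A|=\kappa(\mu+\omega)/s\ge1,\quad|D|\ge1,\quad
|C|=\kappa(\omega)/\eta_i,\quad|BC|=\kappa(\omega)^2/s^2.
\end{equation}
Choosing $\omega$ with $|\re(\mu+\omega)|\le\ell/2$ shows that
$s\le\cosh(\ell/4)<1.01$. Also, by (\ref{compare}),
\begin{equation}\label{hole}
\dist(\mu,\Lambda)\ge2\arcsinh s.
\end{equation}

Now let $g\in Q_i$, and choose $\omega$ with $|\im\omega|\le\pi$. By
(\ref{displacement}) and (\ref{ordinary entries}) we have
$|B|^2+|C|^2<4/3$. Hence
\begin{equation}\label{small}
\kappa(\omega)^2<\tfrac23s^2,\qquad\kappa(\omega)^2<\tfrac43\eta_i^2.
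\end{equation}
In particular $|\omega|\le R:=2\arcsin(\sqrt{2/3}\,s)<1.94$.

If $\Lambda$ had two independent vectors of length at most $R$, every point
of $\CC$ would lie within $R/\sqrt2$ of $\Lambda$. But
$R/\sqrt2<2\arcsinh s$ for $0<s\le1.01$: the left side is convex in $s$, the
right side is concave, and at $s=1.01$ they are less than $1.38$ and greater
than $1.77$ respectively. This would contradict (\ref{hole}). So each
$g\in Q_i$ has $\omega=k\nu$ for an integer $k\ne0$ with $|k\im\nu|\le\pi$.
It follows that $\kappa(\omega)\ge\kappa$.

Since $i$ is crowded, some $g\in Q_i$ has $|k|\ge2$. Therefore
$2|\re\nu|<\log3$ and $h\le R/4<0.485$. For this $g$ we also have
\[
\kappa(\omega)^2\ge\kappa(2\nu)^2=4\kappa^2|\cosh(\nu/2)|^2
\ge4\kappa^2(1-\kappa^2).
\]
So (\ref{small}) gives $s^2>6\kappa^2(1-\kappa^2)$ and
$\eta_i^2>3\kappa^2(1-\kappa^2)$. Since $\kappa^2\le\sinh^2h<1/2$ and
$s<1.01$, the first of these forces $\kappa^2<0.22$. With (\ref{compare}) and
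$\sinh^2(\frac14\log3)<0.0774$, this proves (1) and (2). Every point of $\CC$
is within $\sqrt{L^2/4+h^2}$ of $\Lambda$, so (3) follows from (\ref{hole}).

To prove (4), put $q=\kappa/\eta_i$ and
$S'=\{2|\beta|<\min(\alpha,q\alpha')\}\subset S_i$. Let $y\in S'$ and
$g\in Q_i$. Then $q\le|C|<2$, so $2|\beta|<\gamma:=\min(\alpha,|C|\alpha')$.
Hence
\begin{align*}
|ge|_y^2-|e|_y^2&>(|A|^2-1)\alpha+|C|^2\alpha'-|A||C|\gamma\\
&\ge(|A|-1)(|A|+1-|C|)\gamma\ge0.
\end{align*}
If $g^{-1}y$ were also in $S'$, the same inequality for $g^{-1}y$ and
$g^{-1}$ would read $|e|_y>|ge|_y$. So by (\ref{overlap}), $S'$ embeds in
$N$. In the basis $q^{-1/4}e,\ q^{1/4}e'$, the set $S'$ becomes the set in
(\ref{spindle volume}). Thus $\vol\bar S_i\ge\pi q/4$. Since
$\pi/(4c)>1.148$, this gives (4).
\end{proof}

Next we count the ordinary indices. The selection made in the proof is the
``elder rule'' of persistent homology \cite{eh}.

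\begin{lemma}\label{count}
Suppose that there are $n\ge1$ ordinary indices, and let $\eta$ be the
geometric mean of the numbers $\eta_i$. Then
$L\ge1.86\,(n+1)\arcsinh\eta$.
\end{lemma}

\begin{proof}
Let $i_1<\dots<i_n$ be the ordinary indices, and let $\mathcal E$ be the set
of horoballs in the corresponding pairs. For $a,b\in\mathcal E$ write
$a\sim_kb$ if $[a,b]\in V_{i_k-1}+\FF_p\,\phi(g_0)$. Let $\sim_{n+1}$ be the
relation with only one class. These equivalence relations become coarser as
$k$ grows. The members of the $k$-th pair are inequivalent under $\sim_k$ and
equivalent under $\sim_{k+1}$.

Let $d(a,b)$ be the distance between $z(a)$ and $z(b)$ in $\CC/\Lambda$. By
(\ref{short}), (\ref{wedge}) and (\ref{compare}),
\begin{equation}\label{separated}
a\not\sim_kb\quad\Longrightarrow\quad
\sinh\tfrac12d(a,b)\ge w_{i_k}e^{-(\tau(a)+\tau(b))/2}.
\end{equation}

Order $\mathcal E$ by increasing $\tau$, breaking ties arbitrarily. Call the
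first element of a $\sim_k$-class a \emph{$k$-leader}. A $(k+1)$-leader is
also a $k$-leader. For $k\le n$, let $b_k$ be the later of the leaders of the
two $\sim_k$-classes that meet the $k$-th pair. Let $b_{n+1}$ be the first
element of $\mathcal E$. For $k\le n$, the element $b_k$ is a $k$-leader but
not a $(k+1)$-leader. So $b_1,\dots,b_{n+1}$ are distinct, and
$b_k,\dots,b_{n+1}$ lie in distinct $\sim_k$-classes. Moreover
\begin{equation}\label{leaders}
w_{i_k}e^{-\tau(b_k)}\ge\eta_{i_k}\quad(k\le n),\qquad
w_{i_n}e^{-\tau(b_{n+1})}\ge\max_k\eta_{i_k}\ge\eta.
\end{equation}

Arrange the $b_k$ cyclically according to the projections of the $z(b_k)$ to
the circle of length $L$. Let $d_1,\dots,d_{n+1}$ be the values of $d$ on the
consecutive pairs. At least $n+2-k$ of these pairs are inequivalent under
$\sim_k$. So the pairs can be given the labels $1,2,\dots,n-1,n,n$ in such a
way that a pair labeled $k$ is inequivalent under $\sim_k$. Multiplying the
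inequalities (\ref{separated}) and using (\ref{leaders}), we get
$\prod_j\sinh(d_j/2)\ge\eta^{n+1}$. As $\arcsinh(e^t)$ is convex and
increasing,
\[
\sum_jd_j\ge2(n+1)\arcsinh\eta.
\]

Consider one consecutive pair, and let $b_k$ be its later member in the order
of $\mathcal E$. Then $k\le n$, and the pair is inequivalent under $\sim_k$
because $b_k$ is a $k$-leader. By (\ref{separated}), (\ref{leaders}) and
Lemma \ref{one index},
\[
d_j\ge2\arcsinh\sqrt{3\kappa^2(1-\kappa^2)}\ge2.73\arcsin\kappa\ge2.73\,h.
\]
(For the middle inequality, the ratio of its two sides is decreasing in
$\kappa$, so it suffices to check it at $\kappa^2=0.22$.) The arc of the
circle between the two projections therefore has length at least
$\sqrt{d_j^2-h^2}\ge0.93\,d_j$. These arcs have total length $L$, and the
lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{total}]
Let $\Delta$ denote the sum. By Proposition \ref{deficiency}, the index that
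is not ordinary, if there is one, contributes at most $1-\frac32\ell$, a
positive number. If there are no ordinary indices, the assertion thus follows
from Proposition \ref{U}(3).

Suppose that there are $n\ge1$ ordinary indices. Put
$t=1.148\,\kappa/\eta\in(0,1)$ and $Y=L/\kappa$. By Lemma
\ref{one index}(4) and the inequality of arithmetic and geometric means,
\[
\Delta\le1-\tfrac32\ell+n(1-t)=t+(n+1)(1-t)-\tfrac32\ell.
\]
Since $1/v-1/\sinh v\le v/6$ for $v>0$, and $\eta<1.01$, we have
$1/\arcsinh\eta\le1/\eta+0.15$. So Lemma \ref{count} gives
$n+1\le Y(t+0.173\kappa)/2.135$. Hence
\begin{equation}\label{Delta}
\Delta\le Y\Phi-\tfrac32\ell,\qquad\text{where }\
\Phi=\frac tY+\frac{(t+0.173\kappa)(1-t)}{2.135}.
\end{equation}

On the other hand, the element of $Z$ corresponding to $\nu$ moves a point at
distance $\rho$ from the axis through a distance $d$ given by
\[
\sinh^2(d/2)=\sinh^2(\tfrac12\re\nu)+\kappa^2\sinh^2\rho.
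\]
Note that $\sinh^2(\frac12\log3)=\frac13$, and put
$a=\frac13-\min(\kappa^2,0.0774)$. Proposition \ref{U}(1) and Lemma
\ref{one index}(1) give $\vol(U_Z/Z)\ge\pi\ell a/\kappa^2$. Since
$\ell/\kappa^2=Yh/(\pi\kappa)$ and $h\ge\arcsinh\kappa$, we obtain
\begin{equation}\label{budget}
\tfrac2\pi\vol(U_Z/Z)\ge Y\Psi-\tfrac32\ell,\qquad\text{where }\
\Psi=\frac{\arcsinh\kappa}{\pi\kappa}\Bigl(2a+\tfrac32\kappa^2\Bigr).
\end{equation}

It remains to show that $\Phi\le\Psi$. By Lemma \ref{one index},
\[
Y\ge\frac2\kappa
\Bigl(4\arcsinh^2\sqrt{6\kappa^2(1-\kappa^2)}-\arcsin^2\kappa\Bigr)^{1/2},
\]
and the right side is decreasing in $\kappa$. If $0.173\kappa\le\epsilon$,
maximizing over $t$ gives
\[
\Phi\le\frac{\epsilon}{2.135}
+\frac{2.135}4\Bigl(\frac1Y+\frac{1-\epsilon}{2.135}\Bigr)^2.
\]
The function $(\arcsinh\kappa)/\kappa$ is also decreasing. These facts yield
the following bounds.
\[
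\begin{array}{c|ccccc}
\kappa^2&Y\ge&\epsilon&2a+\frac32\kappa^2\ge&\Phi\le&\Psi\ge\\ \hline
(0,\,0.10]&8.3&0.055&0.6279&0.1951&0.196\\
{}[0.10,\,0.14]&7.9&0.065&0.6618&0.2010&0.205\\
{}[0.14,\,0.22]&7.3&0.082&0.7218&0.2110&0.221
\end{array}
\]
In each case $\Phi<\Psi$, and the proposition follows from (\ref{Delta}) and
(\ref{budget}).
\end{proof}

\section{Drilling}\label{drilling}

The complement of a simple closed geodesic $\gamma$ in a closed hyperbolic
$3$-manifold $M$ carries a finite-volume hyperbolic metric (see
\cite[Section 2]{acs}). We denote the resulting manifold by $M_\gamma$. Agol
and Dunfield \cite[Section 10]{ast} bounded its volume using Perelman's work.
Viaggi \cite{viaggi} used the sigma invariant to obtain a bound with a purely
additive error, up to an unspecified constant. We follow his argument, with a
choice of metric that gives an explicit constant.

\begin{proposition}\label{drill}
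If $\gamma$ has length $\ell$ and is the core of an embedded open tube of
radius $R$, then
\[
\vol M_\gamma\le\vol M+\frac\pi2\bigl(1+e^{-2R}\coth2R\bigr)\ell.
\]
\end{proposition}

\begin{proof}
For a metric $g$ with scalar curvature $S$, set
$I(g)=\int(\max(-S,0)/6)^{3/2}$. On a closed $3$-manifold, H\"older's
inequality shows that the Yamabe constant of $g$ is at least $-6I(g)^{2/3}$.
By Perelman's work, the supremum of the Yamabe constants on a closed
hyperbolic $3$-manifold $M'$ is $-6(\vol M')^{2/3}$; see \cite{anderson} and
\cite[Proposition 93.10]{kl}. So $\vol M'\le I(g)$ for every metric $g$ on
$M'$.

A metric $d\rho^2+e^{2u+2v}d\theta^2+e^{2u-2v}dz^2$, where $u$ and $v$ are
functions of $\rho$, has
\[
S=-2(2u''+3u'^2+v'^2).
\]
The metric of the tube has this form, with $e^{2u}=\sinh\rho\cosh\rho$ and
$u'=\coth2\rho$. Replace the tube by an end $-\infty<\rho\le R$, on which $v$
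is continued as a constant and $u$ as a linear function of slope
$k=\coth2R$. On this end $S=-6k^2$. The torus $\rho=R$ has area
$\pi\ell\sinh2R$, so the end contributes $\frac12k^2\pi\ell\sinh2R$ to $I$.
The tube had volume $\pi\ell\sinh^2R$. Thus the new metric has
\[
I=\vol M+\tfrac\pi2\ell\bigl(k^2\sinh2R-2\sinh^2R\bigr),
\]
which equals the right side of the asserted inequality.

Since $u'$ and $v$ are Lipschitz, we can smooth the metric in an arbitrarily
thin collar of $\rho=R$ while keeping $S$ bounded. Far out in the end, where
the tori have small area, we can bend $u$ to a constant, again keeping $S$
bounded. Both changes alter $I$ by arbitrarily little. The end is now a flat
product, and we truncate it. For any slope, we can fill it with the quotient
of $D\times\mathbf R$ by a screw motion, where $D$ is a rotationally
symmetric disk of non-negative curvature with a cylindrical collar. This adds
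nothing to $I$. So the asserted bound holds for the volume of every
hyperbolic Dehn filling of $M_\gamma$. These volumes converge to
$\vol M_\gamma$ \cite{thurston}.
\end{proof}

\section{Proofs of the main results}\label{main}

\begin{theorem}\label{cusped}
Let $M$ be a non-compact, finite-volume, orientable hyperbolic $3$-manifold,
and let $p$ be a prime. Then $\dim H_1(M;\FF_p)<2.0993\cdot\vol M$.
\end{theorem}

\begin{proof}
Put $r=\dim H_1(M;\FF_p)$. Cao and Meyerhoff \cite{cm} showed that
$\vol M>2.029$, so we may assume $r\ge5$ and take $N=M$ in Sections
\ref{regions}--\ref{crowded}. Each crowded index belongs to exactly one
conjugacy class of subgroups $Z$. So Propositions \ref{deficiency},
\ref{total} and \ref{U}(4) give
\[
\sum_{i=1}^{r-1}\delta_i\le\frac2\pi\Bigl(\vol M-\frac\pi2\Bigr).
\]
By Proposition \ref{disjoint} the sets $\bar S_i$ are disjoint. Therefore
\[
r-1=\sum_{i=1}^{r-1}\Bigl(\frac{\vol\bar S_i}c+\delta_i\Bigr)
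\le\Bigl(\frac1c+\frac2\pi\Bigr)\vol M-1.
\]
Finally, $1/c+2/\pi=2.09924\ldots$.
\end{proof}

\begin{theorem}\label{closed}
Let $M$ be a closed, orientable hyperbolic $3$-manifold, and let $p$ be a
prime. Then
\[
\dim H_1(M;\FF_p)<2.0993\cdot\vol M+4.8\cdot\sys M
\quad\text{and}\quad
\dim H_1(M;\FF_p)<6.17\cdot\vol M.
\]
\end{theorem}

\begin{proof}
The manifold Vol3 has volume $1.01\ldots$ and first homology
$\ZZ/3\oplus\ZZ/6$, so it satisfies both inequalities. Assume that $M$ is not
Vol3. For any simple closed geodesic $\gamma$, the group $\pi_1(M_\gamma)$
surjects onto $\pi_1(M)$. So Theorem \ref{cusped} gives
$\dim H_1(M;\FF_p)<2.0993\cdot\vol M_\gamma$.

By \cite[Theorem 4.1]{gmt}, a shortest geodesic $\gamma$ is the core of an
embedded tube of radius $0.52$. Proposition \ref{drill} then gives
$\vol M_\gamma\le\vol M+2.285\cdot\sys M$, and the first inequality follows.

By \cite{gt}, some closed geodesic $\gamma$, of length $\ell$ say, is the
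core of an embedded tube of radius $\frac12\log3$. This tube has volume
$\pi\ell/3$. Przeworski's density bound \cite[Corollary 4.4]{prz} (see also
\cite[Section 3]{acs}) gives $\pi\ell/3<0.91\cdot\vol M$. By Proposition
\ref{drill},
\[
\vol M_\gamma\le\vol M+\frac{17\pi}{24}\,\ell<2.934\cdot\vol M,
\]
and the second inequality follows.
\end{proof}

\begin{para}\label{ball}
A closed hyperbolic $3$-manifold $M$ with $\ell=\sys M$ contains an embedded
ball of radius $\ell/2$. Hence $\vol M\ge\pi(\sinh\ell-\ell)$. Since
$(\sinh\ell-\ell)/\ell$ is increasing, for each $\ell_0>0$ we have
\begin{equation}\label{systole}
\frac{\sys M}{\vol M}\le
\max\Bigl(\frac{\ell_0}{\vol M},\ \frac{\ell_0}{\pi(\sinh\ell_0-\ell_0)}\Bigr).
\end{equation}
We also recall that $\vol M>0.94$ \cite[Theorem 1.3]{milley}.
\end{para}

\begin{theorem}\label{finite}
With finitely many exceptions up to isometry, a finite-volume orientable
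hyperbolic $3$-manifold $M$ satisfies $\dim H_1(M;\FF_p)<2.1\cdot\vol M$ for
every prime $p$. If $\dim H_1(M;\FF_p)\ge\lambda_W\cdot\vol M$ for some $p$,
then $M$ is closed and $\vol M<1600$.
\end{theorem}

\begin{proof}
By Theorems \ref{cusped} and \ref{closed}, an exception is closed and
satisfies $0.0007\cdot\vol M<4.8\cdot\sys M$. In view of \ref{ball}, this
bounds $\vol M$ above and $\sys M$ below by positive absolute constants. By
the theorem of J\o rgensen and Thurston \cite{thurston}, only finitely many
closed hyperbolic $3$-manifolds satisfy such bounds.

If $M$ is closed and $\vol M\ge1600$, then (\ref{systole}) with $\ell_0=7$
gives $\sys M<\vol M/228$. Since $2.0993+4.8/228<2.121<\lambda_W$, the second
assertion follows from Theorem \ref{closed}.
\end{proof}

\begin{theorem}\label{restricted}
Let $M$ be a closed, orientable hyperbolic $3$-manifold, and let $p$ be a
prime. If $p=2$, or if $\pi_1(M)$ contains no closed orientable surface group
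of genus $2$, $3$ or $4$, then $\dim H_1(M;\FF_p)<4.5\cdot\vol M$.
\end{theorem}

\begin{proof}
Put $r=\dim H_1(M;\FF_p)$. If $\vol M>3.77$, then (\ref{systole}) with
$\ell_0=1.83$ gives $\sys M<0.486\cdot\vol M$, and Theorem \ref{closed} gives
$r<4.44\cdot\vol M$. If $r\le4$, the assertion follows from $\vol M>0.94$. So
we may assume that $\vol M\le3.77$ and $r\ge5$.

Suppose that $p=2$. Then $r\le10$ by \cite{kfree}. If $r\ge6$ then
$\vol M>3.08$ by \cite[Theorem 1.2]{singularII}, and if $r=5$ then
$\vol M>1.22$ by \cite[Theorem 1.1]{acs}. In both cases $r<4.5\cdot\vol M$.

Suppose instead that there are no surface subgroups of genus $2$, $3$ or $4$.
By \cite[Corollary 7.4 and Remark 7.5]{accs}, every subgroup of $\pi_1(M)$ of
rank at most $k=\min(5,r-2)$ is free. If $k=5$ this implies $\vol M>3.77$
\cite[Proposition 12.13]{kfree}, so in fact $r\le6$. Since $k\ge3$, we have
$\vol M>3.08$ by \cite[Corollary 9.3]{singularI}, and again
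$r<4.5\cdot\vol M$.
\end{proof}

\end{document}
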